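\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\bA{\mathbf A}
\def\bH{\mathbf H}
\def\bS{\mathbf S}
\def\LL{\mathcal L}
\def\GG{\mathcal G}
\def\loc{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TC}{TC}

\begin{document}

\title[The Plateau problem for elliptic curvature equations]
{The Plateau problem for\\ uniformly elliptic curvature equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Plateau problem for disk-type surfaces in $\R^3$ whose position, normal and second fundamental form satisfy a uniformly elliptic equation. The equation may be fully nonlinear and need not come from a functional. Let $K_0$ be the supremum of the Gauss curvatures that the equation allows. We prove that a rectifiable Jordan curve of length $L$ bounds a conformal branched solution if
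$$K_0L^2\le 4\pi^2,$$
or if the curve lies in an open ball of radius $R$ with $K_0R^2\le1$. Both constants are optimal. For equations of minimal type we have $K_0=0$, so the theorem of Douglas and Rad\'o for rectifiable curves extends to all of them, and in particular to uniformly elliptic Weingarten surfaces of minimal type. For surfaces of prescribed mean curvature $H$ we obtain existence under the sharp condition $L\sup|H|\le2\pi$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background of the problem}
Let $\Gamma\subset\R^3$ be a rectifiable Jordan curve of length $L$, and let $B\subset\R^2$ be the open unit disk. An $H$-surface spanning $\Gamma$ is a conformal map $u\colon B\to\R^3$ which solves
\begin{equation}\label{H-system}
\Delta u=2(H\circ u)\,D_1u\times D_2u
\end{equation}
and takes $\partial B$ homeomorphically onto $\Gamma$. For $H\equiv0$ such a map always exists, by the work of Douglas \cite{Do} and Rad\'o \cite{Ra}. In general $H$ has to be small: Heinz \cite{He2} showed that a circle bounds no surface of finite area with constant mean curvature $|H|>2\pi/L$.

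Sufficient conditions were found by Heinz \cite{He1}, Wente \cite{We}, Hildebrandt \cite{Hi1,Hi2}, Gulliver \& Spruck \cite{GuS} and Steffen \cite{St1,St2}. Hildebrandt requires $R\sup|H|\le1$ if $\Gamma$ lies in a ball of radius $R$. Steffen requires $A_\Gamma\sup H^2\le\frac{2\pi}3$, where $A_\Gamma$ is the least area of a disk spanning $\Gamma$. As $A_\Gamma\le L^2/4\pi$, this covers the range $L\sup|H|\le\sqrt{2/3}\cdot2\pi$. For convex plane curves and constant $H$, L\'opez \& Montiel \cite{LM2} reached $L|H|<\sqrt3\,\pi$. Duzaar \& Scheven \cite{DS} showed that under Steffen's isoperimetric condition, solutions arise as limits of a heat flow with a Plateau boundary condition. For recent work on the flow with Dirichlet data see Cheng, Lin \& Zhou \cite{CLZ}.

For an arbitrary contour, all these approaches depend on an energy whose Euler--Lagrange system is \eqref{H-system}. The energy selects the parametrization of the boundary and provides the compactness. The same is true of the theory of elliptic parametric integrals, cf.\ Hildebrandt \& von der Mosel \cite{HM}. Most elliptic equations of surface theory come with no such energy. Examples are mean curvatures which depend on the unit normal \cite{BGM}, and the Weingarten relations $H=f(H^2-K)$ studied by Hopf \cite{Ho}, Rosenberg \& Sa Earp \cite{RS} and Fern\'andez, G\'alvez \& Mira \cite{FGM}.

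The existence results for non-variational equations that we know of need a contour in special position. They concern graphs \cite{Ni,GT}, convex plane curves \cite{GMM}, round circles \cite{ALLS}, or curves which already bound a locally convex surface \cite{GS,TW,Sm}. Likewise, the degree arguments of Tomi \& Tromba \cite{TT} and White \cite{Wh} produce embedded minimal disks for curves on the boundary of a convex body. In this paper we treat arbitrary rectifiable contours and arbitrary uniformly elliptic equations.

\subsection{Setting and main results}
Consider an oriented surface in $\R^3$ with unit normal $N$ and shape operator $A$, with the sign chosen as in \eqref{H-system}. We write $A=H\,\mathrm{id}+S$. The trace-free part $S$ belongs to the space $\mathcal S_N$ of symmetric $3\times3$ matrices with $SN=0$ and $\tr S=0$. We use the operator norm on $\mathcal S_N$, so that the Gauss curvature is $K=H^2-|S|^2$.

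Let $G(y,N,S)$ be a continuous real function of $y\in\R^3$, $N\in S^2$ and $S\in\mathcal S_N$. We call the equation $H=G(y,N,S)$ {\bf uniformly elliptic} if for some $k<1$
\begin{equation}\label{elliptic}
|G(y,N,S)-G(y,N,S')|\le k\,|S-S'|\qquad\mbox{for all }y,\ N\mbox{ and }S,S'\in\mathcal S_N.
\end{equation}
This is the usual notion. Indeed, let $\mathcal F(y,N,A)$ be continuous and uniformly elliptic in $A$ with constants $0<\lambda\le\Lambda$. Then $\mathcal F(y,N,H\,\mathrm{id}+S)=0$ has exactly one root $H=G(y,N,S)$. If $A$ and $A'$ are two zeros of $\mathcal F(y,N,\cdot)$, the eigenvalues of $A-A'$ vanish or have opposite signs and a ratio of modulus at most $\Lambda/\lambda$. This gives \eqref{elliptic} with $k=\frac{\Lambda-\lambda}{\Lambda+\lambda}$.

The {\bf Plateau problem} for $G$ asks for a map $u\colon\overline B\to\R^3$ with
\begin{equation}\label{Plateau}
\left\{\begin{array}{c}
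H=G(u,N,S)\quad\mbox{a.e.\ on }\{Du\ne0\},\\[4pt]
u|_{\partial B}\colon\partial B\to\Gamma\mbox{ is a homeomorphism},\\[4pt]
|D_1u|=|D_2u|\mbox{ and }D_1u\cdot D_2u=0\quad\mbox{on }B,
\end{array}\right.
\end{equation}
where $N$ is the unit vector in the direction of $D_1u\times D_2u$. Its solvability is governed by the largest Gauss curvature compatible with the equation,
\begin{equation}\label{K0}
K_0:=\sup_{y,N,S}\big[G(y,N,S)^2-|S|^2\big].
\end{equation}
With $h:=\sup|G(y,N,0)|$, condition \eqref{elliptic} gives $h^2\le K_0\le h^2/(1-k^2)$. The equation is of {\bf minimal type} if planes solve it, that is, if $K_0=0$.

\begin{theorem}\label{main}
Let $G$ satisfy \eqref{elliptic}, and let $\Gamma\subset\R^3$ be a rectifiable Jordan curve of length $L$. Assume one of the following conditions.
\begin{enumerate}
\item[(a)] $K_0L^2\le4\pi^2$.
\item[(b)] $\Gamma$ lies in an open ball of radius $R$ and $K_0R^2\le1$, where in \eqref{K0} the point $y$ may be restricted to this ball.
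\end{enumerate}
Then \eqref{Plateau} has a solution
$$u\in C^0(\overline B,\R^3)\cap W^{1,2}(B,\R^3)\cap W^{2,p}_\loc(B,\R^3),\qquad p=p(k)>2.$$
The zeros of $Du$ in $B$ are isolated. Near a zero $z_o$ we have
\begin{equation}\label{branch}
D_1u-iD_2u=(z-z_o)^m\,c(z)
\end{equation}
with an integer $m\ge1$ and a H\"older continuous map $c$ with $c(z_o)\neq0$, and $N$ extends H\"older continuously to $z_o$. In case {\rm(a)} we have
\begin{equation}\label{area}
\Area(u)\le\frac{L^2}{2\pi+\sqrt{4\pi^2-K_0L^2}},
\end{equation}
and in case {\rm(b)} the surface stays in the ball.
\end{theorem}

By Heinz' example \cite{He2}, neither constant can be increased, even for constant $G$. Smoother data give smoother solutions, as follows.

\begin{theorem}\label{main2}
The solution in Theorem \ref{main} can be chosen with the following properties.
\begin{enumerate}
\item[(i)] Suppose that
\begin{equation}\label{lip}
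|G(y,N,S)-G(y',N',S')|\le C\big[(1+|S|)(|y-y'|+|N-N'|)+|S-S'|\big].
\end{equation}
Then $u$ is locally of class $C^{2,\alpha}$ away from its branch points. It is smooth there if in addition $G$ is smooth.
\item[(ii)] Suppose that $\Gamma$ is a regular $C^2$-curve with total curvature $\TC(\Gamma)$. Then $u\in W^{2,p}(B,\R^3)\subset C^{1,1-2/p}(\overline B,\R^3)$, and the orders $m$ of the interior branch points satisfy
\begin{equation}\label{count}
2\pi\Big(1+\sum m\Big)\le\TC(\Gamma)+K_0\Area(u).
\end{equation}
\end{enumerate}
\end{theorem}

We do not exclude branch points beyond what follows from \eqref{count}. Equations which are not uniformly elliptic, such as $K=1$, are not covered. The ball in (b) is open, so the borderline case of Hildebrandt's theorem is not recovered.

\subsection{Main steps of the proofs}

\subsubsection*{Lifting to graphs in $\R^5$}
We replace a parametrization $\gamma(\vartheta)$ of $\Gamma$ by the curve $(\gamma(\vartheta),\eps e^{i\vartheta})$ in $\R^3\times\R^2$ and look for a graph $(v(x),\eps x)$ over the disk. This is a Dirichlet problem. The monotonicity constraint, the M\"obius group and the branch points have disappeared from it, and the boundary data can be contracted to zero even if $\Gamma$ is knotted. Adding two small components to a map is a device of Morrey \cite{Mo}, and the solvability of the minimal surface system over convex plane domains goes back to Rad\'o, cf.\ \cite[\S7]{Os}. The new point is an extension of the equation $H=G$ to $\R^5$ under which the last two coordinates are harmonic on the surface and the bound $K\le K_0$ survives.

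\subsubsection*{Isoperimetric inequalities in place of an energy}
By Bol's inequality \cite{Bo,BC}, a disk with $K\le1$ and boundary length less than $2\pi$ cannot have area $2\pi$. This gap confines a Leray--Schauder homotopy in case (a). L\'opez \& Montiel \cite{LM1} used the same inequality to study disks of constant mean curvature bounded by a circle. In case (b) we measure the surface in the Klein model of hyperbolic space, where its curvature turns out to be non-positive.

\subsubsection*{Estimates of Cordes type}
In conformal parameters, the map $f=\partial u$ satisfies
$$|\db f|\le k|\partial f|+C|f|^2.$$
Since the Beurling transform is an isometry of $L^2$, this yields $W^{2,p}$-estimates for some $p>2$, as in the theory of Cordes \cite{Co}; see also \cite{AIM}. The estimates hold up to the Plateau boundary. The same isometry lets us pass to weak limits in the fully nonlinear term.

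\subsubsection*{Branch points}
As $\eps\downarrow0$ the graphs converge to a conformal map into $\R^3$. Its Gauss map is quasiconformal up to a lower order term, a structure exploited by Simon \cite{Si}. Together with the similarity principle this leads to \eqref{branch}.

\subsection{Applications}
We single out three classes of equations. In the first one $k=0$ and $K_0=\sup H^2$.

\begin{theorem}\label{applications}
Let $\Gamma\subset\R^3$ be a rectifiable Jordan curve of length $L$.
\begin{enumerate}
\item[(i)] Let $H\colon\R^3\times S^2\to\R$ be continuous. Suppose that
$$L\sup|H|\le2\pi,$$
or that $\Gamma$ lies in an open ball of radius $R$ with $R\sup|H|\le1$. Then $\Gamma$ bounds a conformal solution of $\Delta u=2H(u,N)D_1u\times D_2u$. If $H$ is locally H\"older continuous, then $u\in C^2(B,\R^3)$.
\item[(ii)] Let $f\in C^\infty([0,\infty))$ satisfy $4sf'(s)^2\le k^2<1$ for all $s\ge0$, and let $|f(0)|\,L\le2\pi\sqrt{1-k^2}$. Then $\Gamma$ bounds a branched Weingarten disk with $H=f(H^2-K)$, which is smooth away from its branch points.
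\item[(iii)] For every uniformly elliptic equation of minimal type, $\Gamma$ bounds a branched solution of area at most $L^2/4\pi$. If $\Gamma$ is a regular $C^2$-curve with $\TC(\Gamma)<4\pi$, this solution can be taken to be an immersion of $B$.
\end{enumerate}
\end{theorem}

All three statements follow directly from Theorems \ref{main} and \ref{main2}, with Schauder theory for the last assertion of (i). As far as we know, the length condition in (i) is new even for constant $H$. It is independent of Steffen's area condition.

\section{Notation and preliminaries}

\subsection{Notation}
We identify $\R^2$ with $\C$ and write $\partial=\frac12(D_1-iD_2)$ and $\db=\frac12(D_1+iD_2)$. Let $b_q$ be the norm of the Beurling transform on $L^q(\C,\C^5)$. Then
\begin{equation}\label{Beurling}
\|\partial F\|_q\le b_q\|\db F\|_q
\end{equation}
for compactly supported $F\in W^{1,q}(\C,\C^5)$. We have $b_2=1$, and $b_q\to1$ as $q\to2$ by interpolation; cf.\ \cite[Ch.~4]{AIM}. {\it We fix $p>2$ with $kb_p<1$.}

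For a vector-valued trace-free symmetric bilinear form $Q$ on a Euclidean plane with orthonormal basis $e_1,e_2$ we put
$$|Q|^2:=|Q(e_1,e_1)|^2+|Q(e_1,e_2)|^2.$$
For scalar forms this is the operator norm. Given a metric $g$ on $\overline B$, we let
$$\LL_gw:=\tfrac12g^{ij}D_iD_jw,\qquad D^\circ_gw:=D^2w-(\LL_gw)\,g,$$
and we measure $D_g^\circ w$ with respect to $g$. All $L^q$-norms refer to Lebesgue measure. For the Euclidean metric we drop the index $g$. Then $|D^\circ w|=2|\partial^2w|$ and $|\LL w|=2|\partial\db w|$ for maps $w$ with real components.

For a surface in $\R^5$ we write $\bA$ for the second fundamental form, $\bH=\frac12\tr\bA$ for the mean curvature vector and $\bS$ for the trace-free part of $\bA$. We set $|\bA|^2=|\bH|^2+|\bS|^2$. The Gauss equation reads $K=|\bH|^2-|\bS|^2$. If $U$ is a conformal immersion with metric $e^{2\omega}|dz|^2$ and $f=\partial U$, then
\begin{equation}\label{conf-formulas}
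\LL U=e^{2\omega}\bH,\qquad|\db f|=|f|^2|\bH|,\qquad|\partial f|\ge|f|^2|\bS|.
\end{equation}

\subsection{Isothermal parameters and Bol's inequality}
Let $g$ be a Riemannian metric of class $W^{1,p}$ on $\overline B$. There is an orientation preserving $C^1$-diffeomorphism $\chi$ of $\overline B$ with
$$\chi\in W^{2,p}(B,\R^2)\qquad\mbox{and}\qquad\chi^*g=e^{2\omega}|dz|^2,$$
and we may compose it with M\"obius transformations. Indeed, $g$ is H\"older continuous, so the theorems of Korn--Lichtenstein and Kellogg--Warschawski provide $\chi$ of class $C^{1,\alpha}$. The components of $\chi^{-1}$ are $g$-harmonic. Near $\partial B$ so is $\log|\chi^{-1}|$, which vanishes on $\partial B$. By $L^p$-theory these functions, and the conjugate of the last one, are of class $W^{2,p}$ in the interior and near $\partial B$, respectively.

If $g$ is induced by a $W^{2,p}$-immersion into Euclidean or hyperbolic space, then
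\begin{equation}\label{Liouville}
-\Delta\omega=Ke^{2\omega}
\end{equation}
in the sense of distributions, with $K\in L^{p/2}$ given by the Gauss equation. The usual proof by moving frames applies, as it needs only two derivatives of the immersion.

By a {\it subdisk} we mean a Lipschitz Jordan domain $D\subset B$ with piecewise $C^1$ boundary.

\begin{lemma}\label{lem:Bol}
Let $g$ be as above, with $-\Delta\omega\le K_1e^{2\omega}$ for a constant $K_1\ge0$. Then every subdisk satisfies
\begin{equation}\label{Bol}
\Length(\partial D)^2\ge4\pi\Area(D)-K_1\Area(D)^2.
\end{equation}
If $K_1=0$, every point has distance at most $\Length(\partial B)/2\pi$ from $\partial B$.
\end{lemma}

\begin{proof}
For smooth metrics with curvature at most $K_1$ and smooth simply connected domains, \eqref{Bol} is Bol's inequality \cite{Bo,BC}. Since $\omega$ is uniformly continuous, its mollifications satisfy the hypothesis with $K_1+o(1)$ in place of $K_1$. Approximating $D$ from inside gives \eqref{Bol}.

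For the second claim choose isothermal parameters in which the given point is the origin. As $e^\omega$ is subharmonic, its circular means increase with the radius. The mean length of the radii is therefore at most $\Length(\partial B)/2\pi$.
\end{proof}

\subsection{Two estimates of Cordes type}

\begin{lemma}\label{lem:eps}
There are $\eps_o>0$ and $C$, depending only on $k$ and $p$, with the following property. If $F\in W^{1,p}(B_r,\C^5)$ satisfies
$$|\db F|\le k|\partial F|+\Lambda|F|^2\quad\mbox{a.e.}\qquad\mbox{and}\qquad\Lambda\|F\|_{L^2(B_r)}\le\eps_o,$$
then
$$r\|F\|_{L^\infty(B_{r/2})}+r^{2-2/p}\|DF\|_{L^p(B_{r/2})}\le C\|F\|_{L^2(B_r)}.$$
\end{lemma}

\begin{proof}
Replacing $F$ by $rF(rz)$ we may assume $r=1$. Let $\frac12\le s<t\le1$, and apply \eqref{Beurling} to $\zeta F$ with a cut-off function $\zeta$ between $B_s$ and $B_t$. Because $kb_p<1$, we obtain
$$\|F\|_{W^{1,p}(B_s)}\le C\Lambda\|F\|^2_{L^{2p}(B_t)}+\tfrac C{t-s}\|F\|_{L^p(B_t)}.$$
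On $B_t$ the Gagliardo--Nirenberg inequalities give
$$\|F\|_{2p}^2\le C\|F\|_2\|F\|_{W^{1,p}}\qquad\mbox{and}\qquad\|F\|_p\le C\|F\|_2^{\sigma}\|F\|_{W^{1,p}}^{1-\sigma}$$
with some $\sigma\in(0,1)$. For small $\eps_o$, Young's inequality yields
$$\|F\|_{W^{1,p}(B_s)}\le\tfrac12\|F\|_{W^{1,p}(B_t)}+C(t-s)^{-1/\sigma}\|F\|_{L^2(B_1)}.$$
The standard iteration lemma \cite[Ch.~V, Lemma 3.1]{Gi} removes the first term on the right. Sobolev's embedding completes the proof.
\end{proof}

\begin{lemma}\label{lem:Cordes}
Let $q\in\{2,p\}$ and $b>b_q$, and let $\mathfrak M$ be a compact set of continuous Riemannian metrics on $\overline B$. Then there is a constant $C$ such that
$$\|D_g^\circ w\|_q\le b\,\|\LL_gw\|_q+C\|w\|_{W^{1,q}}$$
for all $g\in\mathfrak M$ and $w\in W^{2,q}\cap W^{1,q}_0(B,\R^3)$.
\end{lemma}

\begin{proof}
First let $g$ be constant and let $w$ have compact support in the plane, or in a closed half-plane with zero boundary values. A linear change of variables makes $g$ Euclidean. After an odd reflection, \eqref{Beurling} applied to $\partial w$ gives $\|D^\circ w\|_q\le b_q\|\LL w\|_q$.

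Next let $w$ be supported in $\overline B\cap B_r(z_o)$ for a small $r$. We freeze $g$ and, if necessary, flatten the boundary. The errors are at most $o(1)\|D^2w\|_q+C\|Dw\|_q$ as $r\to0$, uniformly for $g\in\mathfrak M$. The first of them can be absorbed, since $|D^2w|\le C(|D_g^\circ w|+|\LL_gw|)$. This proves the claim for such $w$.

In general we apply this to $\zeta_iw$, where the $\zeta_i\ge0$ are finitely many $C^2$-functions of small support with $\sum\zeta_i^q=1$ on $\overline B$. Summation by Minkowski's inequality in $\ell^q$ gives the assertion.
\end{proof}

\section{The lifted problem}\label{sec:lift}

\subsection{Normalization}
The hypotheses of Theorem \ref{main} are invariant under translations and homotheties. In case (a) we arrange that
$$L=2\pi\qquad\mbox{and}\qquad K_0\le1.$$
In case (b) we choose a slightly smaller concentric open ball which still contains $\Gamma$, and make it the unit ball. For $|y|>1$ we redefine $G(y,N,S)$ as $G(y/|y|,N,S)$. Then
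$$K_0<1\qquad\mbox{and}\qquad\Gamma\subset\{|y|\le R_0\}\quad\mbox{for some }R_0<1.$$
The solution will lie in the open unit ball, so the change of $G$ does no harm. In both cases we have
\begin{equation}\label{G-bounds}
|G(y,N,S)|\le1+k|S|,\qquad G(y,N,S)^2\le K_0+|S|^2.
\end{equation}

Let $\gamma\colon\R/2\pi\Z\to\Gamma$ be a parametrization of constant speed, and let $\gamma_j$ be $(1-\frac1j)$ times the mollification of $\gamma$ at scale $\frac1j$. We write $\R^5=\R^3\times\R^2$, regard $\R^3$ as a subspace, and put
$$c_{j,t}(\vartheta):=\big(t\gamma_j(\vartheta),\eps_je^{i\vartheta}\big),\qquad\eps_j:=\tfrac1{2j},\quad t\in[0,1].$$
These are smooth regular Jordan curves of uniformly bounded speed. In case (a) their lengths are less than $2\pi$. In case (b) they lie in $\{|Y|\le R_1\}$, where $R_1:=\frac12(1+R_0)$, as soon as $j$ is large.

\subsection{Extension of the equation}
Let $P\colon\R^5\to\R^3$ be the orthogonal projection. We use a parameter $\eta\in(0,\frac12]$, which will be fixed in Lemma \ref{lem:gap}. For a plane $T\subset\R^5$ with oriented orthonormal basis $e_1,e_2$ we write
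$$Pe_1\times Pe_2=J\,n\qquad\mbox{with }J=J(T)\in[0,1]\mbox{ and }|n|=1.$$
If $J>0$, the vector $n\in\R^3$ is determined by $T$, and it is orthogonal to $T$.

Let $Q$ be a trace-free symmetric bilinear form on $T$ with values in $\R^5$. If $J>0$, we define $S(Q)\in\mathcal S_n$ as the trace-free part, on $n^\perp\subset\R^3$, of
$$\sum_{a,b=1}^2\big(Q(e_a,e_b)\cdot n\big)\,Pe_a\otimes Pe_b.$$
It depends linearly on the scalar form $Q\cdot n$. Neither the contraction $P$ nor the passage to the trace-free part increases the operator norm, so that
\begin{equation}\label{S(Q)}
|S(Q)|\le|Q\cdot n|\le|Q|.
\end{equation}
For $Y\in\R^5$ we now set
$$\widehat G(Y,T,Q):=\Big(1-\frac{1-J}\eta\Big)_+\,G\big(PY,n,S(Q)\big)\,n,$$
and $\widehat G:=0$ if $J=0$. This function is continuous and $k$-Lipschitz in $Q$. It takes values in $\R^3\cap T^\perp$ and depends only on the component of $Q$ normal to $T$. If $T\subset\R^3$ and $Y\in\R^3$, it reduces to $G(Y,n,Q\cdot n)\,n$.

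\subsection{The Dirichlet problem for graphs}
Fix $j$. With $v\in W^{2,p}(B,\R^3)$ we associate the graph $X(x):=(v(x),\eps_jx)$, its oriented tangent plane $T$ and its metric
$$g=g[v]:=Dv^{\mathsf T}Dv+\eps_j^2\,\mathrm{id}.$$
Identifying $(\R^2,g)$ with $T$ by means of $DX$, we put $\GG[v]:=\widehat G(X,T,D_g^\circ v)$. The {\bf lifted problem} is
\begin{equation}\label{lifted}
\LL_{g[v]}v=t\,\GG[v]\quad\mbox{in }B,\qquad v(e^{i\vartheta})=t\gamma_j(\vartheta).
\end{equation}

\begin{lemma}\label{lem:geometry}
Let $v\in W^{2,p}(B,\R^3)$ solve \eqref{lifted} for some $t\in[0,1]$. Then the graph satisfies $\bH=t\,\widehat G(X,T,\bS)\in\R^3$ and
\begin{equation}\label{structure}
|\bH|\le1+k|\bS|,\qquad K\le K_0
\end{equation}
almost everywhere. Where $\bH\neq0$ we have $J>1-\eta$ and $\bH\parallel n$, and the scalar form $a:=\bA\cdot n$, with trace-free part $a^\circ$, satisfies
\begin{equation}\label{a-bounds}
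|\tfrac12\tr a|\le1+k|a^\circ|,\qquad\det a\le K_0.
\end{equation}
\end{lemma}

\begin{proof}
We have $D^2X=D^2v$, and the normal part of $D^2X$ is $\bA$. Taking normal parts in \eqref{lifted} gives $\bH=t\,\widehat G(X,T,\bS)$. Where $\bH\ne0$, it follows that $J>1-\eta$, $\bH\parallel n$ and
$$|\bH|=|\tfrac12\tr a|\le|G(v,n,S(\bS))|.$$
By \eqref{S(Q)} we have $|S(\bS)|\le|a^\circ|\le|\bS|$. Thus \eqref{G-bounds} implies \eqref{a-bounds} and \eqref{structure}. Where $\bH=0$, the inequalities \eqref{structure} are trivial.
\end{proof}

\section{Isoperimetric estimates}
We measure the size of a graph by a functional $\Theta$, which is continuous on $C^1(\overline B,\R^3)$. In case (a) we take
$$\Theta(v):=\frac{\Area(X)}{2\pi}.$$
In case (b) we equip the unit ball of $\R^5$ with the Klein metric of curvature $-1$,
$$\frac{|dY|^2}\rho+\frac{(Y\cdot dY)^2}{\rho^2},\qquad\rho:=1-|Y|^2.$$
For large $j$ the hyperbolic lengths of the curves $c_{j,t}$ are bounded by a constant $\ell$. We choose $R_2<1$ such that $\{|Y|<R_2\}$ contains all points of hyperbolic distance at most $\ell/2\pi$ from $\{|Y|\le R_1\}$, and take
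$$\Theta(v):=\frac{\max_{\overline B}|X|}{R_2}.$$
For large $j$ we have $\Theta(0)<1$ in both cases.

\begin{lemma}\label{lem:gap}
There are $\eta\in(0,\frac12]$, $j_o$ and $C_I$ such that the following holds for $j\ge j_o$ and $t\in[0,1]$. If $v$ solves \eqref{lifted} and $\Theta(v)\le1$, then $\Theta(v)<1$, and
\begin{equation}\label{isop}
\Area(X|_D)\le C_I\,\Length(X|_{\partial D})^2\qquad\mbox{for every subdisk }D.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Case (a).} We take $\eta=\frac12$. Since $K\le1$ and $\Area(X)\le2\pi$, Lemma \ref{lem:Bol} gives \eqref{isop} with $C_I=\frac1{2\pi}$. The boundary curve is shorter than $2\pi$, so the choice $D=B$ shows $\Area(X)<2\pi$.

{\bf Case (b).} Let $\widetilde g$ be the metric induced on the graph by the Klein metric, and let $\widetilde K$ be its curvature. Let $\xi$ be the Euclidean normal component of the position vector $X$. We claim that
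\begin{equation}\label{Klein}
\widetilde K=-1+\frac{\rho^2}{(1-|\xi|^2)^2}\,q_\xi,\qquad q_\xi:=(1-|\xi|^2)K+\det(\bA\cdot\xi),
\end{equation}
where $K$, $\bA$ and the determinant refer to the Euclidean metric.

To see this, pass to the hyperboloid model by $\widehat X:=\rho^{-1/2}(X,1)\in\R^{5,1}$. The space $V$ spanned by $\widehat X$, $D_1\widehat X$ and $D_2\widehat X$ is the orthogonal sum of $T\times\{0\}$ and the line through $(\xi,1)$. Modulo $V$ we have $D^2\widehat X\equiv\rho^{-1/2}(\bA,0)$. For vectors $\nu,\nu'\in\R^5$ normal to $T$, the components of $(\nu,0)$ and $(\nu',0)$ orthogonal to $V$ have the Lorentz product
$$\nu\cdot\nu'+\frac{(\nu\cdot\xi)(\nu'\cdot\xi)}{1-|\xi|^2}.$$
Moreover $\det\widetilde g=\rho^{-3}(1-|\xi|^2)\det g$. The Gauss equation in hyperbolic space now gives \eqref{Klein}.

Next we show that $q_\xi\le1$. Where $\bH=0$, both terms of $q_\xi$ are non-positive. At the other points we use Lemma \ref{lem:geometry} and write $\bA=a\,n+\bS'$, where $\bS'$ is trace-free and orthogonal to $n$. Let $s:=v\cdot n$, so that $|s|\le R_2$. Replacing $\xi$ by $sn$ in the definition of $q_\xi$, we find
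$$q_{sn}=\det a-(1-s^2)|\bS'|^2.$$
By \eqref{a-bounds} and $k<1$ it follows that
\begin{equation}\label{qsn}
q_{sn}\le\min\big\{K_0,\ C_1-c_1|\bA|^2\big\}
\end{equation}
with positive constants $C_1$ and $c_1$ depending only on $k$ and $R_2$.

The singular values of $P|_T$ are at least $J>1-\eta$. Hence the vector $v-sn\in P(T)$ has distance at most $C\sqrt\eta$ from $T$. Therefore $|\xi-sn|\le C\sqrt\eta+\eps_j$, and
$$q_\xi\le q_{sn}+C(\sqrt\eta+\eps_j)|\bA|^2.$$
Let $\eta$ be small and $j$ large. If $c_1|\bA|^2\le2C_1$, the right-hand side is at most $1$, because $K_0<1$. Otherwise $q_{sn}\le-\frac12c_1|\bA|^2$ by \eqref{qsn}, and the right-hand side is negative. This proves $q_\xi\le1$.

Since $\rho\le1-|\xi|^2$, we conclude from \eqref{Klein} that $\widetilde K\le0$. We apply Lemma \ref{lem:Bol} to $\widetilde g$ with $K_1=0$. Every point of the graph is within hyperbolic distance $\ell/2\pi$ of the boundary curve, so $\Theta(v)<1$. The Klein metric is comparable to the Euclidean one on $\{|Y|\le R_2\}$, so \eqref{Bol} implies \eqref{isop}.
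\end{proof}

From now on $\eta$ is fixed and $j\ge j_o$.

\section{Compactness of conformal immersions}
We say that $U$ is a {\it normalized disk spanning} the smooth regular curve $c\colon\R/2\pi\Z\to\R^5$ if $U\in W^{2,p}(B,\R^5)$ is a conformal immersion of $\overline B$ and
$$U(e^{i\vartheta})=c(\varphi(\vartheta))$$
for an orientation preserving $C^1$-diffeomorphism $\varphi$ of $\R/2\pi\Z$ which fixes $0$, $\frac{2\pi}3$ and $\frac{4\pi}3$. In suitable isothermal parameters, the graph of a solution of \eqref{lifted} is a normalized disk spanning $c_{j,t}$.

\begin{proposition}\label{prop:compact}
Let $U_l$ be normalized disks spanning curves $c_l$, with boundary maps $\varphi_l$ and metrics $e^{2\omega_l}|dz|^2$. Assume that the $c_l$ have uniformly bounded speed and converge uniformly to an injective curve $c$. Assume further that all $U_l$ satisfy \eqref{structure} and \eqref{isop}. Then the following holds for a subsequence.
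\begin{enumerate}
\item[(i)] The maps $U_l$ converge to a map $U\in W^{1,2}(B,\R^5)$ uniformly on $\overline B$, weakly in $W^{2,p}_\loc(B)$ and in $C^1_\loc(B)$. The $\varphi_l$ converge uniformly to a homeomorphism $\varphi$.
\item[(ii)] The function $\omega:=\log(|DU|/\sqrt2)$ is the sum of a continuous function and a subharmonic function which is not identically $-\infty$. The non-negative measures $\mu_l:=\Delta\omega_l+K_0e^{2\omega_l}$ converge weakly in $B$ to $\mu:=\Delta\omega+K_0e^{2\omega}$.
\item[(iii)] If $c$ is regular and $c_l\to c$ in $C^2$, then the $U_l$ are bounded in $W^{2,p}(B,\R^5)$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: No concentration of energy.}
By \eqref{isop} the Dirichlet integrals of the $U_l$ are bounded. Let $z_o\in\overline B$ and let $\delta>0$ be small. The Courant--Lebesgue lemma gives a radius $r\in(\delta,\sqrt\delta)$ such that $U_l(B\cap\partial B_r(z_o))$ has length at most $C|\log\delta|^{-1/2}$.

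Suppose $z_o\in\partial B$. Since $c$ is injective and $c_l\to c$, the values of $\varphi_l$ at the two ends of this arc are close in $\R/2\pi\Z$ if $\delta$ is small and $l$ is large. By the normalization, $\varphi_l$ maps the short boundary arc between the two ends onto the short arc between these values. Thus the $\varphi_l$ are equicontinuous. As the speeds of the $c_l$ are bounded, the whole boundary of $B\cap B_r(z_o)$ has a short image, and by \eqref{isop} the enclosed area is small.

The same conclusion holds for disks $B_r(z_o)\subset B$. Small disks near $\partial B$ are contained in small disks centered on $\partial B$. Hence
\begin{equation}\label{no-conc}
\lim_{r\downarrow0}\ \sup_l\ \sup_{z_o\in\overline B}\ \int_{B\cap B_r(z_o)}|DU_l|^2\,dx=0.
\end{equation}

{\bf Step 2: Convergence.}
By \eqref{conf-formulas} and \eqref{structure}, the map $f_l:=\partial U_l$ satisfies
\begin{equation}\label{Beltrami}
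|\db f_l|\le k|\partial f_l|+|f_l|^2.
\end{equation}
Lemma \ref{lem:eps} and \eqref{no-conc} give local bounds for $f_l$ in $W^{1,p}$. For $z$ near $\partial B$ and $d:=1-|z|$, they also bound the oscillation of $U_l$ on $B_{d/2}(z)$ by $C\|DU_l\|_{L^2(B_d(z))}$.

Put $z':=z/|z|$. By the Poincar\'e and trace inequalities, the mean values of $U_l$ over $B_{d/2}(z)$ and over $\partial B\cap B_d(z')$ differ by at most $C\|DU_l\|_{L^2(B\cap B_{2d}(z'))}$. The boundary values are equicontinuous, so \eqref{no-conc} shows that $|U_l(z)-U_l(z')|\to0$ as $d\to0$, uniformly in $l$. Thus the $U_l$ are equicontinuous on $\overline B$, and we obtain the convergence in (i). The limit $\varphi$ is weakly monotone of degree one and $U(e^{i\vartheta})=c(\varphi(\vartheta))$. In particular $U$ is not constant.

{\bf Step 3: The conformal factor.}
Let $V_l$ solve $-\Delta V_l=K_0e^{2\omega_l}$ in $B$ with zero boundary values. The right-hand sides are bounded in $L^1(B)$ and in $L^\infty_\loc(B)$. Hence a subsequence of $(V_l)$ converges locally uniformly to a function $V$. By \eqref{Liouville} and \eqref{structure}, $\omega_l-V_l$ is subharmonic, with Riesz measure $\mu_l$. Its exponential converges locally uniformly to $e^{\omega-V}$, which is not identically zero. So $\omega-V$ is subharmonic and $\omega_l\to\omega$ in $L^1_\loc(B)$. This proves (ii).

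The function $\omega_l-V_l$ lies below the Poisson integral of its boundary values, and these are at most $\log(C\varphi_l')$. The integrals $\int\log^+\varphi_l'$ are bounded by $2\pi$. If $\varphi$ were constant on an interval $I$, then $\int_I\varphi_l'\to0$, and Jensen's inequality would give $\int_I\log\varphi_l'\to-\infty$. Then $\omega_l\to-\infty$ locally uniformly in $B$, and $U$ would be constant. Hence $\varphi$ is a homeomorphism, which completes the proof of (i).

{\bf Step 4: Boundary estimates.}
Assume the hypothesis of (iii). Fix $\vartheta_o$ and let $s_o:=\varphi(\vartheta_o)$. For $s$ near $s_o$ and large $l$, we complete $E_1:=c_l'/|c_l'|$ to an orthonormal frame $E_1,\dots,E_5$ whose derivatives with respect to $s$ are uniformly bounded. The function $s\mapsto c_l(s)\cdot c'(s_o)$ has derivative bounded from below near $s_o$. We may therefore regard the frame as a function of $Y\cdot c'(s_o)$, defined for $Y$ in a fixed neighborhood of $c(s_o)$ and uniformly Lipschitz there. By uniform convergence, $U_l$ maps a fixed neighborhood of $e^{i\vartheta_o}$ in $\overline B$ into this set.

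We pass to the conformal coordinate $\vartheta+i\tau$ given by $z=e^{i(\vartheta+i\tau)}$, and let $f_l=\partial U_l$ with respect to this coordinate. Then \eqref{Beltrami} remains valid. On $\{\tau=0\}$ the vector $D_\vartheta U_l$ is parallel to $E_1(U_l)$, and by conformality $D_\tau U_l$ is orthogonal to it. Hence
$$F_l:=\big(E_1(U_l)\cdot f_l,\ iE_2(U_l)\cdot f_l,\ \dots,\ iE_5(U_l)\cdot f_l\big)$$
is real on $\{\tau=0\}$. It arises from $f_l$ by multiplication with a unitary matrix whose gradient is bounded by $C|f_l|$. Consequently
$$|\db F_l|\le k|\partial F_l|+\Lambda|F_l|^2$$
with $\Lambda$ independent of $l$. The extension $F_l(\vartheta-i\tau):=\overline{F_l(\vartheta+i\tau)}$ is of class $W^{1,p}$ and satisfies the same inequality. By \eqref{no-conc} and Lemma \ref{lem:eps}, the $F_l$ are bounded in $W^{1,p}\cap L^\infty$ on a fixed disk around $\vartheta_o$. Since $|Df_l|\le|DF_l|+C|F_l|^2$, a finite covering of $\partial B$ gives (iii).
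\end{proof}

\section{Existence of solutions to the lifted problem}
Throughout this section $j\ge j_o$ is fixed, and $\beta:=\frac12(1-\frac2p)$.

\begin{lemma}\label{lem:apriori}
There is a constant $M=M(j)>0$ such that $\|v\|_{C^{1,\beta}(\overline B)}<M$ whenever $v$ solves \eqref{lifted} for some $t\in[0,1]$ and $\Theta(v)\le1$.
\end{lemma}

\begin{proof}
Let $v_l$ be such solutions, with parameters $t_l\to t$. It suffices to find a subsequence which is bounded in $C^{1,\beta}$. We write the graphs as normalized disks
$$U_l=(v_l\circ\chi_l,\ \eps_j\chi_l),\qquad\chi_l(e^{i\vartheta})=e^{i\varphi_l(\vartheta)}.$$
By Lemmas \ref{lem:geometry} and \ref{lem:gap}, all parts of Proposition \ref{prop:compact} apply. So a subsequence of $(U_l)$ is bounded in $C^{1,\beta}(\overline B)$ and converges in $C^1(\overline B)$ to a conformal map $U$. Let $\chi$ be the limit of the $\chi_l$. Since $\bH\in\R^3$, the diffeomorphisms $\chi_l$ are harmonic, and so is $\chi$.

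We show that $\det D\chi>0$ on $\overline B$. We have $\chi(e^{i\vartheta})=e^{i\varphi(\vartheta)}$ with $\varphi'\ge0$. Hopf's lemma gives $\chi\cdot D_r\chi>0$ on $\partial B$. By conformality,
$$|c_{j,t}'(\varphi)|\,\varphi'=|D_\vartheta U|=|D_rU|\ge\eps_j|D_r\chi|>0\qquad\mbox{on }\partial B.$$
Hence $\det D\chi=\varphi'\,\chi\cdot D_r\chi>0$ there, that is, $|\partial\chi|>|\db\chi|$ on $\partial B$. The holomorphic functions $\partial\chi_l$ have no zeros, so by Hurwitz' theorem neither has $\partial\chi$. The maximum principle for the holomorphic function $\partial\overline\chi/\partial\chi$ now gives $|\db\chi|<|\partial\chi|$ on $\overline B$, as claimed.

It follows that the inverse maps $\chi_l^{-1}$ are bounded in $C^{1,\beta}(\overline B)$. Hence so are the maps $v_l=PU_l\circ\chi_l^{-1}$.
\end{proof}

\begin{theorem}\label{thm:lifted}
For $t=1$, problem \eqref{lifted} has a solution $v\in W^{2,p}(B,\R^3)$ with $\Theta(v)<1$.
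\end{theorem}

\begin{proof}
{\bf Step 1: A compact approximation.}
For $\delta>0$ let $\Pi_\delta$ be the operator which averages over the cells of a finite partition of $B$ into sets of diameter at most $\delta$. It has finite rank, it is a contraction of $L^2$ and of $L^p$, and it tends strongly to the identity as $\delta\downarrow0$. For $v\in W^{2,p}(B,\R^3)$ let $\mathcal T_\delta v:=w$ be the solution in $W^{2,p}(B,\R^3)$ of
$$\LL_{g[v]}w=\Pi_\delta\GG[v]\quad\mbox{in }B,\qquad w(e^{i\vartheta})=\gamma_j(\vartheta).$$
It exists and is unique by \cite[Theorem 9.15]{GT}, and it depends continuously on the metric in $C^0$ and on the right-hand side in $L^p$. The map $v\mapsto\GG[v]\in L^p$ is continuous and bounded on bounded sets, and $W^{2,p}$ embeds compactly into $C^1(\overline B)$. Therefore $\mathcal T_\delta$ is continuous and compact. The equation $v=t\,\mathcal T_\delta v$ means
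\begin{equation}\label{approx}
\LL_{g[v]}v=t\,\Pi_\delta\GG[v],\qquad v(e^{i\vartheta})=t\gamma_j(\vartheta).
\end{equation}

Let $v$ solve \eqref{approx} with $t\in[0,1]$ and $\|v\|_{C^{1,\beta}}\le M$. Then $g=g[v]$ lies in a fixed compact set of metrics. We extend $\gamma_j$ smoothly to $\overline B$ and apply Lemma \ref{lem:Cordes} to $v-t\gamma_j$, with $q=p$ and $b_p<b$, $kb<1$. This gives
$$\|D_g^\circ v\|_p\le b\|\LL_gv\|_p+C\le kb\|D_g^\circ v\|_p+C.$$
Hence $\|v\|_{W^{2,p}}<M'$ for a constant $M'$ which is independent of $\delta$ and $t$.

{\bf Step 2: The Leray--Schauder alternative.}
The set
$$\mathcal O:=\big\{v\in W^{2,p}(B,\R^3):\ \|v\|_{W^{2,p}}<M',\ \|v\|_{C^{1,\beta}}<M,\ \Theta(v)<1\big\}$$
is a bounded open neighborhood of $0$. If $\mathrm{id}-t\mathcal T_\delta$ has no zero on $\partial\mathcal O$ for $t\in[0,1]$, its degree on $\mathcal O$ equals one. Thus for each $\delta$ there is a solution $(t_\delta,v_\delta)\in[0,1]\times\overline{\mathcal O}$ of \eqref{approx} with $t_\delta=1$ or $v_\delta\in\partial\mathcal O$. By Step 1 this means that
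\begin{equation}\label{alternative}
t_\delta=1,\qquad\mbox{or}\qquad\|v_\delta\|_{C^{1,\beta}}=M,\qquad\mbox{or}\qquad\Theta(v_\delta)=1.
\end{equation}
Along a sequence $\delta\downarrow0$ we have $t_\delta\to t$, and $v_\delta\to v$ weakly in $W^{2,p}$ and strongly in $C^{1,\beta}(\overline B)$.

{\bf Step 3: The limit equation.}
Put $g_\delta:=g[v_\delta]$, $\lambda_\delta:=\LL_{g_\delta}v_\delta$ and $\lambda:=\LL_{g[v]}v$. Then $\lambda_\delta\rightharpoonup\lambda$ in $L^2$, so that
\begin{equation}\label{Pythagoras}
\|\lambda_\delta-t\GG[v]\|_2^2=\|\lambda_\delta-\lambda\|_2^2+\|\lambda-t\GG[v]\|_2^2+o(1).
\end{equation}
Let $X_\delta$ be the graph of $v_\delta$ and $T_\delta$ its tangent plane. By dominated convergence, $\widehat G(X_\delta,T_\delta,D^\circ_{g_\delta}v)\to\GG[v]$ in $L^2$. We use \eqref{approx}, the Lipschitz bound for $\widehat G$, and then Lemma \ref{lem:Cordes} with $q=2$ for the map $v_\delta-v-(t_\delta-t)\gamma_j$. With $b>1$ and $kb<1$ we obtain
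$$\|\lambda_\delta-t\GG[v]\|_2\le k\|D^\circ_{g_\delta}(v_\delta-v)\|_2+o(1)\le kb\,\|\lambda_\delta-\lambda\|_2+o(1).$$
Comparison with \eqref{Pythagoras} shows that $\lambda=t\GG[v]$. So $v$ solves \eqref{lifted}, and $\Theta(v)\le1$.

By Lemmas \ref{lem:gap} and \ref{lem:apriori} we have $\Theta(v)<1$ and $\|v\|_{C^{1,\beta}}<M$. For small $\delta$ this leaves only the first possibility in \eqref{alternative}. Hence $t=1$.
\end{proof}

\section{Passage to the limit; proofs of Theorems \ref{main} and \ref{main2}}

For $j\ge j_o$ we write the graph from Theorem \ref{thm:lifted} as a normalized disk $U_j$ spanning $c_{j,1}$. The curves $c_{j,1}$ converge uniformly to $\gamma$. By Lemmas \ref{lem:geometry} and \ref{lem:gap} we may apply Proposition \ref{prop:compact}\,(i) and (ii). The last two components of $U_j$ are bounded by $\eps_j$. Thus a subsequence converges to a conformal map
$$u\in C^0(\overline B,\R^3)\cap W^{1,2}(B,\R^3)\cap W^{2,p}_\loc(B,\R^3)$$
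which takes $\partial B$ homeomorphically onto $\Gamma$.

In case (b) we have $|u|\le R_2<1$. In case (a), Lemma \ref{lem:Bol} shows that $\alpha_j:=\Area(U_j)$ satisfies $4\pi\alpha_j-K_0\alpha_j^2\le L^2$. Since $K_0\alpha_j\le2\pi$, the number $\alpha_j$ is at most the right-hand side of \eqref{area}. Lower semicontinuity gives \eqref{area}.

Let $e^{2\omega}|dz|^2$ be the metric induced by $u$, and let $Z:=\{z\in B:Du(z)=0\}$.

\subsection{The equation}
Let $\zeta\in C_0^\infty(B\setminus Z)$. By \eqref{conf-formulas} and Lemma \ref{lem:geometry},
$$\LL U_j=e^{2\omega_j}\,\widehat G(U_j,T_j,D^\circ U_j),$$
where $T_j$ is the tangent plane of $U_j$. The norm of $D^\circ U_j$ as a form on $T_j$ is $e^{-2\omega_j}$ times its Euclidean norm. So the right-hand side is $k$-Lipschitz in $D^\circ U_j$ for the Euclidean norm.

On the support of $\zeta$, the quantities $U_j$, $T_j$ and $\omega_j$ converge uniformly, and the limit planes lie in $\R^3$. With $\Psi:=e^{2\omega}G(u,N,S)N$ we therefore obtain
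$$\|\zeta(\LL U_j-\Psi)\|_2\le k\|\zeta D^\circ(U_j-u)\|_2+o(1)=k\|\zeta\LL(U_j-u)\|_2+o(1).$$
In the last step we used that $\|D^\circ w\|_2=\|\LL w\|_2$ for $w=\zeta(U_j-u)$. Weak convergence gives
$$\|\zeta(\LL U_j-\Psi)\|_2^2=\|\zeta\LL(U_j-u)\|_2^2+\|\zeta(\LL u-\Psi)\|_2^2+o(1).$$
Hence $\LL u=\Psi$ on $B\setminus Z$. Since $\LL u=e^{2\omega}HN$, the map $u$ solves \eqref{Plateau}.

\subsection{The branch points}
By Proposition \ref{prop:compact}\,(ii), the relatively closed set $Z=\{\omega=-\infty\}$ is polar, and so $\mathcal H^1(Z)=0$. On $B\setminus Z$, the bound $|H|\le1+k|S|$ implies $H^2+|S|^2\le C-CK$. Writing
$$\mathcal J(N):=N\cdot(D_1N\times D_2N)=Ke^{2\omega},$$
we get
\begin{equation}\label{Gauss}
|DN|^2\le-C\mathcal J(N)+Ce^{2\omega}\qquad\mbox{a.e.\ on }B\setminus Z.
\end{equation}
On $B\setminus Z$ the measure $\mu$ has density $(K_0-K)e^{2\omega}$. As $\mu$ is locally finite in $B$ and $e^{2\omega}$ is locally bounded, $|DN|^2$ is integrable over $B'\setminus Z$ for every $B'\Subset B$. Closed sets of zero length are removable for Sobolev functions. Hence $N\in W^{1,2}_\loc(B,S^2)$.

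Fix $z_o\in B$ and a disk $B'\Subset B$ around it with $\int_{B'}|DN|^2\le1$. For concentric disks $B_r\subset B'$ with any center and almost every radius, we have
\begin{equation}\label{sphere-isop}
\Big|\int_{B_r}\mathcal J(N)\,dx\Big|\le C\ell_r^2,\qquad\ell_r:=\int_{\partial B_r}|DN|\,d\mathcal H^1.
\end{equation}
This is trivial if $\ell_r$ exceeds a fixed small constant. Otherwise $N(\partial B_r)$ lies in a cap of radius $\ell_r$. Then $N|_{\partial B_r}$ has a $W^{1,2}$-extension to $B_r$ with values in that cap, and by Stokes' theorem the Jacobian integral of this extension has modulus at most $C\ell_r^2\le1$. It differs from $\int_{B_r}\mathcal J(N)$ by a multiple of $4\pi$, so the two integrals agree.

Let $B_{2\varrho}\subset B'$. We choose $r\in(\varrho,2\varrho)$ with $\ell_r\le\varrho^{-1}\int_{B_{2\varrho}}|DN|$. Then \eqref{Gauss} and \eqref{sphere-isop} give
$$\frac1{\varrho^2}\int_{B_\varrho}|DN|^2\,dx\le C\Big(\frac1{\varrho^2}\int_{B_{2\varrho}}|DN|\,dx\Big)^2+C\sup_{B'}e^{2\omega}.$$
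By Gehring's lemma \cite[Ch.~V]{Gi}, $N$ is of class $W^{1,q}$ near $z_o$ for some $q\in(2,p)$. In particular it is H\"older continuous.

For $f:=\partial u$ we have $|\db f|=|H||f|^2\le C|DN||f|$ almost everywhere. So $\db f=\mathcal Af$ with a complex matrix $\mathcal A\in L^q$. On a small disk around $z_o$, the Cauchy transform and the contraction principle provide an invertible matrix $\Phi\in W^{1,q}$ with $\db\Phi=\mathcal A\Phi$. Then $\Phi^{-1}f$ is holomorphic. It does not vanish identically, because $Z$ has no interior points. Hence the zeros of $f$ are isolated and \eqref{branch} holds. This completes the proof of Theorem \ref{main}.\qed

\subsection{Higher regularity}
We prove Theorem \ref{main2}\,(i). Near a point of $B\setminus Z$, the surface is the graph of a function $\psi\in W^{2,p}$. This function solves an equation $\mathcal F(x,\psi,D\psi,D^2\psi)=0$ which is uniformly elliptic. By \eqref{lip}, $\mathcal F$ is Lipschitz in its first three arguments with constant $C(1+|D^2\psi|)$.

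The difference quotients $w$ of $\psi$ are therefore bounded in $W^{1,p}$ and satisfy
$$|a^{ij}D_iD_jw|\le\sigma\,(1+|Dw|),\qquad\sigma:=C(1+|D^2\psi|)\in L^p,$$
with measurable, uniformly elliptic coefficients $a^{ij}$. For $F:=\partial w$ this implies
$$|\db F|\le k'|\partial F|+C\sigma(1+|F|)\qquad\mbox{with }k'<1.$$
Choose $q\in(2,p)$ with $k'b_q<1$, and let $\zeta$ be a cut-off function. By H\"older's inequality and interpolation,
$$\|\sigma\zeta F\|_q\le\delta\|D(\zeta F)\|_q+C_\delta\|\zeta F\|_2\qquad\mbox{for every }\delta>0.$$
So \eqref{Beurling} bounds $D(\zeta F)$ in $L^q$, uniformly in the increment. Thus $\psi\in W^{3,q}_\loc\subset C^{2,\alpha}_\loc$. If $G$ is smooth, Schauder theory shows that $\psi$ is smooth. The conformal parametrization $u$ has the same regularity as the surface.

\subsection{Smooth contours}
We prove Theorem \ref{main2}\,(ii). If $\Gamma$ is a regular $C^2$-curve, then $c_{j,1}\to\gamma$ in $C^2$. By Proposition \ref{prop:compact}\,(iii) we have $u\in W^{2,p}(B,\R^3)$ and $U_j\to u$ in $C^1(\overline B)$.

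The Gauss--Bonnet theorem applies to the graphs, since they are $W^{2,p}$-limits of smooth graphs with the same boundary curve. It gives
$$\mu_j(B)=\int_B(K_0-K)e^{2\omega_j}\,dx\le K_0\Area(U_j)+\TC(c_{j,1})-2\pi.$$
In the limit we obtain $\mu(B)\le K_0\Area(u)+\TC(\Gamma)-2\pi$. Near a branch point of order $m$, the function $\omega-m\log|z-z_o|$ is continuous by \eqref{branch}. Hence the non-negative measure $\mu$ has an atom of mass $2\pi m$ at $z_o$. Summing over the branch points gives \eqref{count}.\qed

\end{document}
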